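\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Birationality and limits of cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that being birational to a cubic hypersurface is preserved under specialization in smooth proper families of complex varieties, in every dimension. For hypersurfaces of degree at most two this is the theorem of Kontsevich-Tschinkel \cite{KT}, and for each degree bound $d\geq 4$ it is false. The proof computes the birational volume of an arbitrary degeneration of smooth cubics: it is the class of a semistable limit. We also show, in all characteristics, that a non-ruled limit of varieties birational to cubics is birational to a smooth cubic.
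\end{abstract}

\section{Introduction.}

Suppose that the very general fibre of a smooth proper family of complex varieties is birational to a hypersurface of degree at most $d$. Is the same true of every fibre? We show that the answer is yes exactly when $d\leq 3$ (Theorem \ref{theorem:specialization} and Proposition \ref{prop:sharp}). The new case is $d=3$. It follows from a formula for the birational volume of any degenerating family of smooth cubics (Theorem \ref{theorem:volume}), and this in turn comes from a property of the singularities of semistable cubics (Proposition \ref{prop:hyperbolic}). The same property controls non-ruled limits in positive and mixed characteristic (Theorem \ref{theorem:ruled}).

For $d\leq 2$ the question asks whether rationality specializes. This was proved for threefolds by de Fernex-Fusi \cite{dFF} and in general by Kontsevich-Tschinkel \cite{KT}, after Nicaise-Shinder \cite{NS} had treated stable rationality. For larger $d$ it is a birational counterpart of Mori's question \cite{Mori} on smooth limits of hypersurfaces, which is studied by Ottem-Schreieder \cite{OS}. We know of no printed statement of the birational question for cubics.

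The results of \cite{KT} give the answer when the cubics themselves have a smooth or nodal limit. The difficulty is that they may degenerate badly while the given family stays smooth. One can arrange for their limit to be semistable, but such a cubic can have a large singular locus. Semistable cubics were analyzed by Allcock \cite{Allcock} in dimension three and by Laza \cite{Laza} in dimension four, and Park \cite{Park} proved that their singularities are canonical in higher dimensions as well. This is not enough for our purpose, since canonical singularities can contribute to the volume. We show that those of a semistable cubic never do, and we need no classification.

Our results bear on the rationality problem for hypersurfaces, which is surveyed by Schreieder \cite{Schreieder}. Hotchkiss \cite{Hotchkiss} and B\"ohning-Graf von Bothmer-Pirutka-Zhang \cite{BBPZ} have shown by degeneration that very general hypersurfaces of degree at least four are stably irrational in all dimensions. For cubics this is known in dimension three, by Engel-de Gaay Fortman-Schreieder \cite{EGFS}, and is open in higher dimensions. \emph{We do not decide that problem.} We prove that two of the standard tools for it, the volume and the specialization of ruledness, can only reduce it to the same problem for another smooth cubic. The last section says this precisely.

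The arguments are short. We use the Hilbert-Mumford criterion, a Morse lemma with parameters, and the invariant of Kontsevich-Tschinkel in its relative form. Throughout we have to work at non-closed points, and to keep their residue fields unchanged.

\section{Cubics and degenerations in brief.}

This section lists the known facts that we use. Varieties are integral. A \emph{cubic} is an integral cubic hypersurface, possibly singular. A \emph{point} of a scheme need not be closed, and $\kappa(\xi)$ is the residue field of the point $\xi$.

The letter $R$ stands for the local ring of a smooth complex curve $B$ at a closed point $0$, or for a complete discrete valuation ring with algebraically closed residue field. Its fraction field is $K$ and its residue field is $k$. The special fibre of an $R$-scheme $\cT$ is $T_0$. In the first case we spread out $R$-schemes of finite type over $B$, and shrink $B$ around $0$ when needed.

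{\bf Birational types of cubics.}
Over an algebraically closed field, a cubic with a triple point is a cone. A cubic with a double point is rational, by projection from that point. So a cubic of dimension $n$ is either rational or birational to $X\times \PP^{n-m}$, where $X$ is a smooth cubic of dimension $m\geq 1$. In particular, singular cubics are ruled. Conversely, each of these varieties is birational to a cubic. Thus ``birational to a cubic'' and ``birational to a hypersurface of degree at most three'' mean the same in positive dimension.

{\bf Semistability.}
Suppose that the variables of a form $F$ can be given integer weights $w_1,\dots,w_N$ such that
\begin{equation}
\label{equation:weights}
\sum_i w_i<0 \qquad\text{and every monomial of $F$ has weight $\geq 0$.}
\end{equation}
Then $F$ is unstable for $\operatorname{SL}_N$. Indeed, the weights $Nw_i-\sum_j w_j$ add up to zero and are positive on every monomial of $F$. For example, cones are unstable.

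A smooth cubic is semistable, because its discriminant is non-zero. The semistable reduction theorem of invariant theory then says the following. Given a smooth cubic over $K$, there are a finite extension of $R$ and a choice of coordinates and equation for which the equation has integral coefficients and semistable reduction. See Mumford \cite[Lemma 5.3]{Mumford}, and Seshadri \cite{Seshadri} and Burnol \cite{Burnol} for mixed characteristic. We call the resulting hypersurface $\cX\subseteq \PP^{n+1}_R$ a \emph{semistable model}. The word ``semistable'' always has this meaning below.

{\bf The birational volume.}
Let $\cT$ be a complex variety of dimension $n+1$ with a dominant morphism to $B$. Choose a proper birational morphism $h\colon \cT'\to \cT$ such that $\cT'$ is smooth and the reduced fibre $\bigcup_i D_i$ over $0$ has simple normal crossings. A \emph{stratum} of codimension $c\geq1$ is an irreducible component $S$ of an intersection of $c$ of the $D_i$. Kontsevich-Tschinkel \cite[Section 4]{KT} prove, by weak factorization, that
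$$
\sum_S (-1)^{c(S)-1}\,[\,S\times \PP^{c(S)-1}\to T_0\,]
$$
does not depend on $h$. The sum is taken in the free abelian group on $n$-dimensional varieties over $T_0$, up to birational equivalence over $T_0$.

For a point $\xi\in T_0$, keep only the strata whose generic point maps to $\xi$, and forget the map to $T_0$. This defines an element $\partial(\cT,\xi)$ of the free abelian group on birational classes of complex $n$-folds. When $\cT$ is proper over $B$, its \emph{volume} is the finite sum
$$
\partial(\cT)=\sum_{\xi\in T_0}\partial(\cT,\xi).
$$

{\bf Rules for the volume.}
Four rules follow from the freedom to choose $h$.
\begin{enumerate}
\item[(V1)] Suppose $\cT\to B$ is smooth at $\xi$. If $\xi$ is the generic point of a component $Z$ of $T_0$ then $\partial(\cT,\xi)=[Z]$. Otherwise $\partial(\cT,\xi)=0$.
\item[(V2)] If $\cU\to\cT$ is \'etale and sends $\xi'$ to $\xi$, with $\kappa(\xi')=\kappa(\xi)$, then $\partial(\cU,\xi')=\partial(\cT,\xi)$.
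\item[(V3)] Suppose $\cT_1$ and $\cT_2$ are proper over a $B$-variety $\cW$ and birational over $\cW$. Then for each $\zeta\in W_0$,
$$
\sum_{\xi\mapsto\zeta}\partial(\cT_1,\xi)=\sum_{\xi\mapsto\zeta}\partial(\cT_2,\xi).
$$
In particular the volume depends only on the birational class of the generic fibre.
\item[(V4)] The volume of $\cT\times\PP^a$ is obtained from that of $\cT$ by multiplying each term by $\PP^a$.
\end{enumerate}
For (V2), pull $h$ back to $\cU$. The fibres over $\xi'$ and $\xi$ are isomorphic, and the isomorphism matches the generic points of the strata. For (V1), restrict to the smooth locus and take $h$ to be the identity. For (V3), use one resolution that dominates both models. For (V4), use $h\times\operatorname{id}$.

{\bf Ruled residue fields.}
In Subsection \ref{subsection:ruled} we use two theorems on valuations.
\begin{itemize}
\item Abhyankar \cite[Proposition 3]{Abhyankar}: let a valuation of the fraction field of a regular local ring $A$ of dimension $e\geq 2$ dominate $A$, with residue field of transcendence degree $e-1$ over that of $A$. Then this residue field is a simple transcendental extension of a field containing the residue field of $A$.
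\item Nagata and Ohm \cite{Ohm}: let $E(u)$ be a simple transcendental extension of $E$, with a valuation whose residue field is not algebraic over that of $E$. Then the residue field of $E(u)$ is a simple transcendental extension of a finite extension of that of $E$.
\end{itemize}

\section{Hessians, semistable cubics and local equations.}

Here we isolate a class of singularities, show that semistable cubics belong to it, and put its members in a normal form. Everything in this section holds in all characteristics.

\subsection{Split fibres.}

A quadratic form $q$ has the polar form $b(w,w')=q(w+w')-q(w)-q(w')$. We say that $q$ \emph{contains a hyperbolic plane} if there are vectors with $q(w)=q(w')=0$ and $b(w,w')=1$.

If $q(w)=0$ and $b(w,w')=1$, then $w$ and $w'-q(w')w$ are such a pair. So when $q$ contains no hyperbolic plane, each zero of $q$ lies in the kernel of $b$. The zeros then form a linear subspace.

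{\bf Split points.}
Let $\cT$ be flat and of finite type over $R$, of relative dimension $n$, and let $\xi$ be a singular point of $T_0$. Suppose that near $\xi$ the scheme $\cT$ is a hypersurface $f=0$ in a smooth $R$-scheme $\cP$. Write $\fm$ for the maximal ideal of $\cO_{P_0,\xi}$. The reduction $\bar f$ lies in $\fm^2$, and its class in $\fm^2/\fm^3$ is a quadratic form over $\kappa(\xi)$. We call $\xi$ \emph{split} if this form contains a hyperbolic plane.

We call the fibre $T_0$ \emph{split} if it is integral and normal and all its singular points are split. Smooth connected fibres are split. So are integral complex fibres of dimension $\geq2$ with only ordinary double points. The condition is preserved by finite extension of $R$.

{\bf The determinantal cubic: the Hessian.}
We will follow one example through the paper. Let $F$ be the determinant of a symmetric $3\times3$ matrix $(x_{ij})_{0\leq i,j\leq 2}$ over $\CC$. It defines a semistable cubic fourfold \cite{Laza}, singular along the Veronese surface. On the chart $x_{00}=1$,
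$$
F=uv-z^2,\qquad u=x_{11}-x_{01}^2,\quad v=x_{22}-x_{02}^2,\quad z=x_{12}-x_{01}x_{02}.
$$
Every point of the surface $u=v=z=0$ is split, including its generic point.

By contrast, consider a cubic $x_0z_0^2+x_1z_1^2+G(y,z)$, which is singular along the line $y=z=0$. A general closed point of the line is split. Its generic point is not, because $-x_1/x_0$ is not a square. The next subsection shows that this behavior always forces instability.

\subsection{Semistable cubics.}

Let $F$ be a cubic form on a vector space $V$ of dimension $n+2$ over $k$. Write
$$
F(x+w)=F(x)+H_w(x)+H_x(w)+F(w),
$$
where $H_x(w)$ is linear in $x$ and quadratic in $w$. The polar form of $H_x$ is $\Theta(x,-,-)$, for a symmetric trilinear form $\Theta$. In a basis $(e_i)$ of $V$, the coefficients of the monomials $x_i^3$, $x_ix_j^2$ and $x_ix_jx_l$ with distinct indices are
$$
F(e_i),\qquad H_{e_i}(e_j),\qquad \Theta(e_i,e_j,e_l).
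$$
A vector $x$ is singular when $F(x)=0$ and $H_w(x)=0$ for all $w$.

\begin{prop}{\bf (normality)}
\label{prop:normal}
If $n\geq 2$ and $F$ is semistable, then the hypersurface $F=0$ is integral and normal. It is either smooth or rational.
\end{prop}
\begin{proof}
If $F$ has a linear factor $x_0$, give $x_0$ weight $2$ and the other $n+1$ variables weight $-1$. This satisfies (\ref{equation:weights}). So $F$ is irreducible.

Suppose the singular locus has a component $S$ of dimension $n-1$. A general plane section is an integral plane cubic with at least $\deg S$ singular points. Hence $\deg S=1$, and in suitable coordinates $F\in(x_0,x_1)^2$. Give $x_0$ and $x_1$ weight $1$ and the other $n$ variables weight $-2$. This again satisfies (\ref{equation:weights}). So the hypersurface is regular in codimension one, and therefore normal.

Since it is not a cone, any singular closed point is a double point.
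\end{proof}

\begin{prop}{\bf (hyperbolic planes)}
\label{prop:hyperbolic}
If $F$ is semistable, then every singular point $\xi$ of the hypersurface $F=0$ is split. In particular, the special fibre of a semistable model of dimension $n\geq2$ is split.
\end{prop}
\begin{proof}
Put $\kappa=\kappa(\xi)$, and let $s\in V\otimes\kappa$ be a vector representing $\xi$.

We first compare $H_s$ with the form in the definition of a split point. Work on an affine chart containing $\xi$, with $s$ normalized accordingly. Write the equation as $\sum_{i\leq j}a_{ij}t_it_j$, where the $t_i$ are regular parameters at $\xi$. Its Taylor expansion at the $\kappa$-point $s$ starts with $\sum a_{ij}(\xi)\,dt_i\,dt_j$. It also starts with the form that $H_s$ induces on $(V\otimes\kappa)/\kappa s$. The $dt_i$ are linearly independent at $\xi$ because $k$ is perfect. So $\xi$ is split if and only if $H_s$ contains a hyperbolic plane over $\kappa$.

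Suppose that it does not. Let $A\subseteq V$ be the linear span of the closure of $\xi$, and put $\alpha=\dim A\geq 1$. A linear form on $V$ vanishes at $s$ exactly when it vanishes on $A$. Therefore
$$
N=\{w\in V \mid H_s(w)=0\}=\{w\in V\mid H_a(w)=0 \text{ for all } a\in A\}.
$$
By the first description, $N$ is a linear subspace and lies in the kernel of $\Theta(s,-,-)$. Thus
\begin{equation}
\label{equation:kernel}
\Theta(a,w,w')=0\qquad\text{for } a\in A,\ w\in N,\ w'\in V.
\end{equation}
By the second description, $N$ is the zero set of $\alpha$ homogeneous polynomials over an algebraically closed field. So its codimension $\gamma$ is at most $\alpha$. It also contains every singular vector of $V$, and so it contains $A$.

Choose a basis of $A$ made of singular vectors, extend it to a basis of $N$, and extend that to a basis of $V$. Call the three groups of coordinates $x$, $y$ and $z$. No monomial of $F$ is divisible by an $x_i^2$, since the corresponding basis vector is singular. By the definition of $N$ and by (\ref{equation:kernel}), no other monomial is divisible by an $x_ix_j$ or an $x_iy_j$. Hence
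$$
F=\sum_{i=1}^{\alpha}x_i\,Q_i(z_1,\dots,z_\gamma)+G(y,z).
$$
Give the $x$'s weight $-2$, the $y$'s weight $0$ and the $z$'s weight $1$. Every monomial has weight $\geq0$, and the weights add up to $\gamma-2\alpha<0$. By (\ref{equation:weights}), $F$ is unstable.
\end{proof}

\subsection{Local equations.}

Two pointed $R$-schemes will be called \emph{locally equivalent} if a third one has \'etale maps to both which preserve the marked points and their residue fields. The following is the usual splitting lemma, with attention paid to these fields.

\begin{prop}{\bf (local form)}
\label{prop:local}
Let $\xi$ be a singular point of a split fibre $T_0$. There are a smooth integral affine $R$-scheme $\cW$ of relative dimension $n-1$, a point $\zeta\in W_0$, and a non-zero function $g$ on $\cW$ vanishing at $\zeta$, such that $(\cT,\xi)$ is locally equivalent to
$$
\cV=\{uv=g\}\subseteq \Aff^2\times\cW\qquad\text{at the point } (0,0,\zeta).
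$$
The field $\kappa(\zeta)=\kappa(\xi)$ has transcendence degree at most $n-2$ over $k$.
\end{prop}
\begin{proof}
Let $f$ and $\cP$ be as in the definition. Choose regular parameters $x_1,\dots,x_e$ of $\cO_{P_0,\xi}$ for which
$$
\bar f=\sum_{i\leq j\leq e}a_{ij}x_ix_j,\qquad a_{11}(\xi)=a_{22}(\xi)=0,\quad a_{12}(\xi)=1.
$$
Add functions $x_{e+1},\dots,x_{n+1}$ that give a separating transcendence basis of $\kappa(\xi)$ over $k$. Lift all of these to $\cP$. After shrinking $\cP$ they are \'etale coordinates over $R$.

Consider the map $(x_3,\dots,x_{n+1})\colon\cP\to\Aff^{n-1}_R$ and the critical locus of $f$ along its fibres,
$$
\cW=\{\partial f/\partial x_1=\partial f/\partial x_2=0\}.
$$
This contains $\xi$, and we write $\zeta$ for $\xi$ regarded as a point of $\cW$. The matrix of second derivatives of $f$ in $x_1,x_2$ is invertible at $\xi$. So we can shrink $\cW$ to be affine, connected and \'etale over $\Aff^{n-1}_R$. Put $g=-f|_{\cW}$.

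The scheme $\cP'=\cP\times_{\Aff^{n-1}_R}\cW$ is \'etale over $\cP$, and it has a diagonal section over $\cW$. Let $\xi'$ be the image of $\zeta$ under this section. For $i=1,2$ let $y_i$ be the difference of the two pullbacks of $x_i$. Then $y_1,y_2$ are \'etale coordinates over $\cW$, and near $\xi'$ they generate the ideal of the section. The function $f+g$ vanishes along the section, and so do its derivatives in $y_1$ and $y_2$. Thus near $\xi'$,
$$
f+g=ay_1^2+by_1y_2+cy_2^2.
$$
On the fibre over $\zeta$ we have $x_3=\dots=x_e=0$ and $y_i=x_i$. Comparing quadratic terms there gives $(a,b,c)(\xi')=(0,1,0)$.

Adjoin a root $\tau$ of $a+b\tau+c\tau^2=0$. This is \'etale at the point above $\xi'$ where $\tau=0$, and the residue field does not change. Set
$$
u=y_2-\tau y_1,\qquad v=(b+c\tau)y_1+cy_2.
$$
Then $f=uv-g$. At the marked point $du=dy_2$ and $dv=dy_1$, so $(u,v)$ gives an \'etale map to $\Aff^2\times\cW$ near that point. The locus $f=0$ is the required common neighborhood.

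Since $T_0$ is normal, $\xi$ has codimension at least two in it, which gives the bound on the transcendence degree. Normality also shows that $g\neq0$, because $uv=0$ is not normal at $(0,0,\zeta)$.
\end{proof}

\section{Birationality.}

In this section the base is a complex curve $B$. The variety $uv=g$ may be very singular, but we will not have to resolve it. It is part of a conic bundle that is birationally trivial over $\cW$, and the trivial bundle can be used for the computation.

\begin{prop}{\bf (volume of a split fibre)}
\label{prop:split-volume}
If $\cT$ is a variety, proper and flat over $B$, and $T_0$ is split, then $\partial(\cT)=[T_0]$.
\end{prop}
\begin{proof}
By (V1) it is enough to show that $\partial(\cT,\xi)=0$ at each singular point $\xi$ of $T_0$. Take $\cW$, $\zeta$ and $g$ from Proposition \ref{prop:local}, and form
$$
\overline{\cV}=\{uv=g\,w^2\}\subseteq\PP^2\times\cW.
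$$
This is flat over $\cW$ with smooth generic fibre, so it is a variety. Its fibre over $\zeta$ is a pair of lines meeting at $\nu=([0:0:1],\zeta)$. By (V2),
$$
\partial(\cT,\xi)=\partial(\overline{\cV},\nu).
$$

At every other point of this fibre, $\overline{\cV}$ is smooth over $\cW$ and hence over $B$. The residue field of such a point has transcendence degree at most $n-1$, so it is not a generic point of the fibre over $0$. By (V1) it contributes nothing. For the same reasons, no point of $\PP^1\times\cW$ above $\zeta$ contributes.

The projection $[u:v:w]\mapsto[u:w]$ is a birational map $\overline{\cV}\dashrightarrow\PP^1\times\cW$ over $\cW$. So (V3) gives $\partial(\overline{\cV},\nu)=0$.
\end{proof}

For ordinary double points this proposition is known from \cite{NS,KT}.

\begin{thm}{\bf (volume of a family of cubics)}
\label{theorem:volume}
Let $\cX$ be a semistable model of a smooth cubic of dimension $n\geq2$ over $\CC(B)$. Then $\partial(\cX)=[X_0]$, and this remains true after every finite base change. If $X_0$ is singular, then $\partial(\cX)=[\PP^n]$.
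\end{thm}
\begin{proof}
A base change of a semistable model is a semistable model. Now combine Propositions \ref{prop:normal}, \ref{prop:hyperbolic} and \ref{prop:split-volume}.
\end{proof}

{\bf The determinantal cubic: the volume.}
Take the family $F+t^2G=0$, with $G$ a general cubic form. Blowing up the Veronese surface in the central fibre gives a normal crossing fibre with two components. One is birational to the determinantal cubic. The other is the quadric bundle $uv-z^2+Gw^2=0$ over the Veronese surface, and the two meet along the conic bundle $uv=z^2$. All three are rational, so the volume is $[\PP^4]+[\PP^4]-[\PP^4]$.

\begin{thm}{\bf (birationality to a cubic specializes)}
\label{theorem:specialization}
Let $\cY\to B$ be proper and flat, with $Y_0$ smooth and connected or, more generally, split. If the geometric generic fibre is birational to a cubic, then so is $Y_0$. The same holds with ``stably birational'' in both places.

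Consequently, if a smooth proper morphism of complex varieties has connected fibres, and its very general fibre is birational to a cubic, then every fibre is birational to a cubic.
\end{thm}
\begin{proof}
Suppose that the geometric generic fibre of $\cY\times\PP^a$ is birational to a cubic, for some $a\geq 0$, and let $n$ be its dimension. We show that $Y_0\times\PP^a$ is birational to a cubic. This gives the first two statements, since the product of a cubic with a projective space is birational to a cubic.

We may replace $B$ by a finite cover. Then the generic fibre of $\cY\times\PP^a$ is birational over $\CC(B)$ to $\PP^n$, or to $X\times\PP^{n-m}$ for a smooth cubic $X$ of dimension $m\geq1$. On any such cover, Proposition \ref{prop:split-volume} and (V4) give
$$
\partial(\cY\times\PP^a)=[Y_0\times\PP^a].
$$
We compute the left side again using (V3).

In the rational case it is $[\PP^n]$. If $m\geq2$, pass to a further cover on which $X$ has a semistable model. By Theorem \ref{theorem:volume} the volume is $[X_0\times\PP^{n-m}]$, which is the class of a cubic.

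If $m=1$, pass to a cover on which $X$ has a regular model whose special fibre is a smooth elliptic curve or a cycle of $r\geq2$ rational curves. The cycle has volume $r[\PP^1]-r[\PP^1]=0$. By (V4) this would give $[Y_0\times\PP^a]=0$, which is absurd. So $Y_0\times\PP^a$ is birational to the product of an elliptic curve with $\PP^{n-1}$, and hence to a cubic.

For the last statement, join a given point of the base to a very general point by an irreducible curve, and let $B$ be its normalization. A very general fibre over $B$ is isomorphic to the geometric generic fibre, compatibly with an isomorphism of the ground fields \cite[Lemma 2.1]{Vial}. So the first statement applies.
\end{proof}

\begin{prop}{\bf (failure in higher degree)}
\label{prop:sharp}
For every $d\geq4$ there is a smooth projective family whose general fibre is birational to a hypersurface of degree $d$, and whose special fibre is not birational to any hypersurface of degree at most $d$.
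\end{prop}
\begin{proof}
Classical facts about curves suffice. Let non-hyperelliptic curves of genus $g=d-1\geq 3$ specialize to a hyperelliptic one. Projecting a canonical curve from $g-3$ of its general points gives a birational plane model of degree $g+1=d$. On the hyperelliptic curve, the map given by a special linear system factors through the double cover of $\PP^1$. So a birational plane model comes from a non-special line bundle with at least three sections, and has degree at least $g+2$.
\end{proof}

\section{Application to degeneration arguments.}

A variety birational to a cubic has many models, and they can degenerate in ways that are not visible in the space of cubic forms. The results above apply to all of these models at once. We give one consequence for stable birational types, and then treat ruledness.

\subsection{Stable birational types.}

The torsion subgroup of $H^3(-,\mathbf{Z})$ is a stable birational invariant of smooth projective varieties \cite{AM}. It vanishes for projective spaces and for smooth hypersurfaces.

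\begin{prop}{\bf (no torsion in the limit)}
Let $\cY\to B$ be proper and flat with $Y_0$ split. Suppose a smooth projective model of $Y_0$ has torsion in $H^3(-,\mathbf{Z})$. Then the very general fibre is not stably birational to a cubic of any dimension. In particular this holds for a very general quartic double solid.
\end{prop}
\begin{proof}
By the list of birational types of cubics, $Y_0$ is not stably birational to a cubic. Apply Theorem \ref{theorem:specialization} and \cite[Lemma 2.1]{Vial}. For the last statement take $Y_0$ to be the double solid of Artin-Mumford \cite{AM}, whose singularities are ten ordinary double points.
\end{proof}

This is the degeneration by which Voisin \cite{Voisin} proved that a very general quartic double solid is not stably rational.

\subsection{Non-ruled limits.}
\label{subsection:ruled}

Now let $R$ be a complete discrete valuation ring with algebraically closed residue field, with no restriction on the characteristics. The volume is not available here, but the local form still is. In the next theorem $\cY$ need not be proper. So $Y_0$ can be an open part of any component of multiplicity one in any degeneration.

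\begin{thm}{\bf (non-ruled limits are smooth cubics)}
\label{theorem:ruled}
Let $\cY$ be a smooth $R$-scheme of finite type with geometrically integral fibres. Suppose that its geometric generic fibre is birational to a cubic $X$ of dimension $n\geq2$, and that $Y_0$ is not ruled. Then $X$ is smooth. After a finite extension of $R$ it has a model whose special fibre is a smooth cubic birational to $Y_0$.
\end{thm}
\begin{proof}
After a finite extension of $R$, the function field of $\cY$ is $K(X)$. The local ring $\cO$ of $\cY$ at the generic point of $Y_0$ is a valuation ring of $K(X)$. Its residue field $k(Y_0)$ has transcendence degree $n$ over $k$.

We use the theorem of Nagata and Ohm in the following form.
\begin{itemize}
\item[$(\ast)$] Let $E$ have transcendence degree $n-1$ over $K$. Then no valuation ring of $E(u)$ dominating $R$ has residue field $k(Y_0)$.
\end{itemize}
Indeed, the residue field of $E$ has transcendence degree at most $n-1$ over $k$, so $Y_0$ would be ruled.

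A singular cubic becomes ruled over a finite extension of $K$. So $(\ast)$ shows that $X$ is smooth, and we may assume that it has a semistable model $\cX$. Let $\xi\in X_0$ be the center of $\cO$ on $\cX$.

Suppose that $\xi$ is a singular point of $X_0$. It is split by Proposition \ref{prop:hyperbolic}, so Proposition \ref{prop:local} applies. Let $A$, $A'$ and $A''$ be the local rings of $\cX$, of $\cV$ and of their common neighborhood at the marked points. These are normal domains. The ring $A''$ is a localization of an \'etale algebra over each of the other two, with the same residue field.

The local map from $A$ to the henselization $\cO^h$ therefore extends to $A''$. The extension is injective, because every non-zero ideal of $A''$ meets $A$ in a non-zero ideal. Restricting the valuation of $\cO^h$ to the fraction field of $A'$ gives a valuation ring $\cO'$ that dominates $A'$. Its henselization $\cO'^h$ embeds in $\cO^h$. The map $A'\to\cO'^h$ also extends to $A''$, and by the uniqueness of such extensions the map $A''\to\cO^h$ factors through $\cO'^h$. So
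$$
K(X)\subseteq\operatorname{Frac}\cO'^h\subseteq\operatorname{Frac}\cO^h.
$$
The two outer fields have residue field $k(Y_0)$, and hence so does $\cO'$. But the fraction field of $A'$ is $E(u)$, where $E$ is the function field of $\cW$. This contradicts $(\ast)$.

So $\cX$ is smooth over $R$ at $\xi$. If $\xi$ were not the generic point of $X_0$, Abhyankar's theorem would make $Y_0$ ruled. Thus $\cO=\cO_{\cX,\xi}$, and $Y_0$ is birational to $X_0$. Since $X_0$ is not rational, it is smooth by Proposition \ref{prop:normal}.
\end{proof}

\section{Remark on the stable rationality of cubics.}

It is well known that singular cubics are of no direct use in a specialization argument, because they are ruled. This left open the possibility that an exceptional component of a resolved degeneration, or a degeneration of some other birational model, could carry an obstruction.

Theorems \ref{theorem:volume} and \ref{theorem:ruled} exclude this for two methods. The stable birational volume of Nicaise-Shinder \cite{NS}, as used by Nicaise-Ottem \cite{NO}, is the image of $\partial$ among stable birational classes after a sufficiently divisible base change. For a family of smooth cubics of dimension at least two over a curve, it is therefore the class of a point or the class of one smooth cubic of the same dimension. Likewise, in Koll\'ar's method of reduction modulo $p$ \cite{Kollar}, any non-ruled component of multiplicity one is birational to a smooth cubic.

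This is not evidence that cubics are stably rational. Very general cubic threefolds are not \cite{EGFS}, and both theorems apply to them. We make no claim about obstructions that use the way in which the components of a degeneration meet, and the stable rationality of very general cubics of dimension at least four remains open.

\footnotesize
\begin{thebibliography}{BBPZ26}

\bibitem[Abh56]{Abhyankar} S. Abhyankar, On the valuations centered in a local domain, \emph{Amer. J. Math.} 78 (1956), 321--348.

\bibitem[All03]{Allcock} D. Allcock, The moduli space of cubic threefolds, \emph{J. Algebraic Geom.} 12 (2003), 201--223.

\bibitem[AM72]{AM} M. Artin and D. Mumford, Some elementary examples of unirational varieties which are not rational, \emph{Proc. London Math. Soc.} (3) 25 (1972), 75--95.

\bibitem[BBPZ26]{BBPZ} C. B\"ohning, H.-C. Graf von Bothmer, A. Pirutka and Z. Zhang, Stable irrationality of quartic hypersurfaces, arXiv:2611.15702.

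\bibitem[Bur92]{Burnol} J.-F. Burnol, Remarques sur la stabilit\'e en arithm\'etique, \emph{Internat. Math. Res. Notices} (1992), 117--127.

\bibitem[dFF13]{dFF} T. de Fernex and D. Fusi, Rationality in families of threefolds, \emph{Rend. Circ. Mat. Palermo} 62 (2013), 127--135.

\bibitem[EGFS25]{EGFS} P. Engel, O. de Gaay Fortman and S. Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, preprint, 2025.

\bibitem[Hot26]{Hotchkiss} J. Hotchkiss, The rationality problem for hypersurfaces of degree at least five, arXiv:2610.10509.

\bibitem[Kol95]{Kollar} J. Koll\'ar, Nonrational hypersurfaces, \emph{J. Amer. Math. Soc.} 8 (1995), 241--249.

\bibitem[KT19]{KT} M. Kontsevich and Yu. Tschinkel, Specialization of birational types, \emph{Invent. Math.} 217 (2019), 415--432.

\bibitem[Laz09]{Laza} R. Laza, The moduli space of cubic fourfolds, \emph{J. Algebraic Geom.} 18 (2009), 511--545.

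\bibitem[Mor75]{Mori} S. Mori, On a generalization of complete intersections, \emph{J. Math. Kyoto Univ.} 15 (1975), 619--646.

\bibitem[Mum77]{Mumford} D. Mumford, Stability of projective varieties, \emph{Enseign. Math.} 23 (1977), 39--110.

\bibitem[NO22]{NO} J. Nicaise and J. C. Ottem, Tropical degenerations and stable rationality, \emph{Duke Math. J.} 171 (2022), 3023--3075.

\bibitem[NS19]{NS} J. Nicaise and E. Shinder, The motivic nearby fiber and degeneration of stable rationality, \emph{Invent. Math.} 217 (2019), 377--413.

\bibitem[Ohm83]{Ohm} J. Ohm, The ruled residue theorem for simple transcendental extensions of valued fields, \emph{Proc. Amer. Math. Soc.} 89 (1983), 16--18.

\bibitem[OS20]{OS} J. C. Ottem and S. Schreieder, On deformations of quintic and septic hypersurfaces, \emph{J. Math. Pures Appl.} 135 (2020), 140--158.

\bibitem[Par25]{Park} S. G. Park, The GIT stability and Hodge structures of hypersurfaces via minimal exponent, preprint, 2025.

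\bibitem[Sch25]{Schreieder} S. Schreieder, Rationality of hypersurfaces, arXiv:2510.13679.

\bibitem[Ses77]{Seshadri} C. S. Seshadri, Geometric reductivity over arbitrary base, \emph{Adv. Math.} 26 (1977), 225--274.

\bibitem[Via13]{Vial} C. Vial, Algebraic cycles and fibrations, \emph{Doc. Math.} 18 (2013), 1521--1553.

\bibitem[Voi15]{Voisin} C. Voisin, Unirational threefolds with no universal codimension 2 cycle, \emph{Invent. Math.} 201 (2015), 207--237.

\end{thebibliography}

\end{document}
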